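\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}\newcommand{\HH}{\mathcal H}\newcommand{\EE}{\mathcal E}\newcommand{\TT}{\mathcal T}
\newcommand{\GL}{\mathrm{GL}_2^+(\R)}\newcommand{\hyp}{\mathrm{hyp}}\newcommand{\odd}{\mathrm{odd}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Nm}{Nm}
\newtheorem{Main}{Theorem}\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}[Theorem]{Claim}
\theoremstyle{definition}
\newtheorem*{Remark}{Remark}
\newtheorem*{Guide}{Reader's guide}
\numberwithin{equation}{section}

\begin{document}
\title[Orbit closures in $\mathcal Q(1,1,1,1)$]{Orbit closures in $\mathcal Q(1,1,1,1)$ and hyperelliptic Veech surfaces with trace field of maximal degree}
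\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a translation surface in the hyperelliptic locus $\LL\subset\HH^\odd(2,2)$ has a dense $\GL$-orbit unless it covers a surface of lower genus. This determines the orbit closures in the stratum $\mathcal Q(1,1,1,1)$. The same method completes the classification of hyperelliptic Veech surfaces of genus $g\ge3$ with trace field of degree $g$: they all come from regular polygons.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $\LL\subset\HH^\odd(2,2)$ be the locus of hyperelliptic translation surfaces of genus three with two zeros, both at Weierstrass points. It is equivariantly isomorphic to the principal stratum $\mathcal Q(1,1,1,1)$ in genus two. Hubert, Lanneau and M\"oller \cite{HLM} proved that a surface in $\LL$ has a dense orbit under three hypotheses: it comes from Thurston's construction, its trace field is cubic, and it has a completely periodic direction that is not parabolic. They also noted that covers of surfaces of genus one or two do not have dense orbits.

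Later work reduced the problem to closed orbits. By Eskin--Mirzakhani--Mohammadi \cite{EMM} and Aulicino--Nguyen \cite{AN}, a surface in $\LL$ that is not a cover either has a dense orbit or is a Veech surface. These Veech surfaces form finitely many orbits. For cubic trace fields this is due to Bainbridge--Habegger--M\"oller \cite{BHM}, who rely on Matheus--Wright \cite{MW}; the locus $\LL$ is the one case in genus three where their proof is not effective. For quadratic trace fields it follows from Eskin--Filip--Wright \cite{EFW}. We show that there are no such orbits at all.

\begin{Main}\label{A}
A surface $(X,\omega)\in\LL$ satisfies
$$\overline{\GL\cdot(X,\omega)}=\LL$$
if and only if it is not a translation cover of a surface of genus one or two. In particular, every surface in $\LL$ with cubic trace field has a dense orbit.

The proper orbit closures in $\LL$ are the locus of double covers of surfaces in $\HH(2)$, the closed orbits in that locus, and the orbits of square-tiled surfaces.
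\end{Main}

The closed orbits in $\HH(2)$ were classified by McMullen \cite{Mc}. The statement about cubic fields extends to every genus.

\begin{Main}\label{B}
Let $(X,\omega)$ be hyperelliptic of genus $g\ge3$, with exactly two zeros, both at Weierstrass points. If its trace field has degree $g$, then its orbit is dense in its hyperelliptic locus.
\end{Main}

A Veech surface is \emph{algebraically primitive} if the degree of its trace field equals its genus. Theorem~\ref{B} rests on the following classification, in which the zeros are arbitrary.

\begin{Main}\label{Cl}
Up to the action of $\GL$, the hyperelliptic algebraically primitive Veech surfaces of genus $g\ge3$ are
\begin{enumerate}
\item the double regular $(2g+1)$-gon and the regular $(4g+2)$-gon, when $2g+1$ is prime;
\item the regular $4g$-gon, when $g$ is a power of two.
\end{enumerate}
\end{Main}

Two parts of Theorem~\ref{Cl} were known. The component $\HH^\hyp(g-1,g-1)$, where M\"oller \cite{Mo3} had proved finiteness, was settled by Winsor \cite{Wi} for $g=3$ and by Lee \cite{Le1} in general. We quote that case. Lee \cite{Le2} also settled $\HH^\hyp(2g-2)$ for $g\ge5$. The new cases are $\HH^\hyp(4)$, $\HH^\hyp(6)$, and all hyperelliptic loci that are not components of strata.

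\begin{Remark}
We do not prove the analogue of Theorem~\ref{B} for three or more zeros. There Theorem~\ref{Cl} excludes closed orbits, but we do not exclude intermediate orbit closures.
\end{Remark}

\begin{Guide}
On the Teichm\"uller curves in question, the Hodge bundle is a sum of lines of eigenforms. As in \cite{BHM}, we compare this splitting with the Harder--Narasimhan filtration found by Yu and Zuo \cite{YZ}. In $\LL$ the two non-tautological lines have the same degree, so the comparison forces no eigenform to vanish anywhere. It shows instead that the ratio of the values of an eigenform at the two zeros is constant along the curve. We exploit this by expanding the eigenforms near a cusp, to first and second order.

Section~\ref{conf} describes the cusps and the expansion, and Section~\ref{eig} collects the constraints on eigenforms. Section~\ref{secL} treats $\LL$. Sections~\ref{several} and~\ref{minimal} treat the other hyperelliptic loci and are not needed for Theorem~\ref{A}. The three theorems are deduced in Section~\ref{closures}.
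\end{Guide}

\section{Background}\label{back}

Let $(X,\omega)$ be a translation surface of genus $g\ge3$ with hyperelliptic involution $\iota$. Then $\omega^2$ descends to a quadratic differential $q$ on the sphere $X/\iota$, with simple poles and with zeros $x_1,\dots,x_n$ of orders $d_1,\dots,d_n\ge1$. The \emph{hyperelliptic locus} of $(X,\omega)$ consists of all such surfaces with the same orders $d_i$. The case $n=1$ gives the two hyperelliptic components, and $\LL$ is the case $n=2$, $d_1=d_2=1$. A zero of odd order lies under a Weierstrass point, and a zero of even order has two preimages.

The holomorphic forms on $X$ are the forms $f\omega$ with $f\in R(X)$, where $R(X)$ is the space of rational functions on the sphere with poles only at the $x_i$, of order at most $\lceil d_i/2\rceil$. If $f$ has pole order $k_i\ge0$ at $x_i$, we define its \emph{weight} to be $\max_i 2k_i/(d_i+2)$.

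The trace field $K$ is generated by the traces of the Veech group. The rational span of the periods of $\omega$ is a $K$-vector space of dimension at least two. Hence a surface with $[K:\Q]=g$ does not cover a surface of lower genus.

Suppose that $(X,\omega)$ is a Veech surface. A finite cover $C$ of its Teichm\"uller curve carries a family of curves that extends to a stable family over the compactification $\overline C$, with the zeros of $\omega$ as disjoint sections through smooth points. Each cusp comes from a decomposition into cylinders of commensurable moduli, and its monodromy is a multitwist in these cylinders. The stable curve is obtained by replacing each cylinder by two half-infinite ones. See \cite{Ve,Mo3}.

\begin{Theorem}[M\"oller \cite{Mo1,Mo2}]\label{moeller}
The variation of Hodge structures over $C$ is an orthogonal sum $\bigoplus_\sigma\mathbb L_\sigma\oplus\mathbb M$, where $\sigma$ runs over the embeddings of the totally real field $K$. The $\mathbb L_\sigma$ are Galois conjugate and have rank two. The $(1,0)$-part of $\mathbb L_{\rm id}$ is spanned by $\omega$ and has degree $-\chi(C)/2$ on $\overline C$. If $[K:\Q]=g$, the difference of any two zeros of $\omega$ is torsion in the Jacobian.
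\end{Theorem}

\emph{In Sections~\ref{conf}--\ref{minimal}, $(X,\omega)$ is a hyperelliptic Veech surface with $[K:\Q]\ge g-1$.} Then $\mathbb M$ has rank zero or two, so there are $g$ summands $\mathbb L_1=\mathbb L_{\rm id},\dots,\mathbb L_g$ of rank two. The bundle of stable forms over $\overline C$ splits accordingly into line bundles, $\EE=\EE_1\oplus\dots\oplus\EE_g$. We call $f\neq0$ an \emph{eigenfunction} if $f\omega$ lies in some $\EE_k$.

\section{Configurations}\label{conf}

In this section we fix a cusp, with stable curve $X_0$, and describe the forms on the nearby curves.

\subsection{The tree}
A cylinder preserved by $\iota$ projects to a disc in the sphere, and a pair of exchanged cylinders projects to an annulus. So $X_0/\iota$ is a tree of spheres, which we call \emph{vertices}. Every vertex contains a zero of $q$. An exchanged pair of cylinders joins two vertices and is called a \emph{link}. An invariant cylinder is attached to one vertex and is called a \emph{leg}. Links and legs are the \emph{edges}.

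An edge marks a point, or \emph{puncture}, on each vertex that it meets. For a puncture $p$ of a link, $\bar p$ denotes the other puncture of that link. For a leg we put $\bar p=p$. Let $r_e$ be the circumference and $\mu_e$ the modulus of a cylinder of the edge $e$. The total area $W_e$ of the edge is $\mu_er_e^2$ for a leg and $2\mu_er_e^2$ for a link. Quantities attached to an edge are also indexed by its punctures.

For a vertex $Z$, let $\tilde Z$ be the normalization of its preimage in $X_0$. We multiply $\omega$ by $2\pi i$, so that it has residues $\pm r_p$ at the two points of $\tilde Z$ above $p$. The cusp is \emph{rational} if every $\tilde Z$ is a union of spheres.

The stable forms on $X_0$ are the forms $f\omega$ with $f\in R_0$. Here $R_0$ is the $g$-dimensional space of continuous functions on the tree that are rational on each vertex, with poles only at the $x_i$, of order at most $\lceil d_i/2\rceil$. Such a function has a value $f(e)$ at every edge. We define $\hat R_0\supset R_0$ by allowing poles of order $d_i/2+1$ at the zeros of even order, so that $f\omega$ may have simple poles above them.

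\subsection{Plumbing}
At each puncture choose a coordinate $\xi_p$ in which $\omega=\pm r_p\,d\xi_p/\xi_p$. It is unique up to a constant factor, which we are free to choose. Open the nodes by the equations $\xi_p\xi_{\bar p}=t_e$, with one parameter for each edge. This gives hyperelliptic curves $(X_t,\omega)$ over a polydisc. Away from the nodes, and in particular near the zeros of $\omega$, neither the curve nor the form depends on $t$.

Moving in the Teichm\"uller disc changes only the heights and twists of the cylinders. After a vertical stretch the $\mu_e$ are therefore integers, and near the cusp $C$ is given by
$$t_e=c_e\,\varepsilon^{\mu_e},\qquad c_e\ne0,$$
for a local parameter $\varepsilon$. An edge is \emph{active} if its modulus is minimal. We put $\dot t_e=c_e$ for active edges and $\dot t_e=0$ for the others. We shall use two evident facts. If a holomorphic function of $t$ vanishes along $C$, then its linear part vanishes at $\dot t$. The product of $t_e$ and a unit does not vanish along $C$.

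The \emph{mean} of a function $f$ on an edge $e$ is $\langle f\rangle_e=\int_\gamma f\omega/\int_\gamma\omega$, where $\gamma$ is a core curve. At a rational cusp the core curves span a Lagrangian subspace. Hence each $f\in\hat R_0$ extends uniquely to a function $f^t$ on $X_t$ with the same bounds on its poles, such that $\langle f^t\rangle_e=f(e)$ for all $e$ and the residues of $f^t\omega$ above the $x_i$ are constant. It depends holomorphically on $t$. In the cylinder at $p$ it has an expansion
\begin{equation}\label{laurent}
f^t=f(p)+\sum_{k\ge1}\bigl(f^t_{p,k}\,\xi_p^k+f^t_{\bar p,k}\,t_p^k\,\xi_p^{-k}\bigr).
\end{equation}
Write $\theta_p(f)=f^0_{p,1}=\frac{df}{d\xi_p}(p)$. For $p\in Z$, let $h_{p,k}\omega$ be the form on $\tilde Z$ that has principal part $\xi_p^{-k}\omega$ above $p$ and no other poles, and put $h_p=h_{p,1}$. Finally let
$$B^t(f,\tilde f)=\sum_eW_e\langle f^t\tilde f^t\rangle_e.$$
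The next lemma is a version of the usual plumbing formulas, for which see \cite{HN}.

\begin{Lemma}\label{plumb}
Let the cusp be rational and let $f,\tilde f\in\hat R_0$. On a vertex $Z$, away from the punctures,
\begin{equation}\label{rec}
f^t=f+\sum_{p\in Z}\sum_{k\ge1}t_p^k\,f^t_{\bar p,k}\,h_{p,k}.
\end{equation}
Moreover
\begin{equation}\label{Bexp}
B^t(f,\tilde f)=\sum_eW_ef(e)\tilde f(e)+2\sum_p\mu_pr_p^2\,t_p\,\theta_p(f)\theta_{\bar p}(\tilde f)+O(t^2).
\end{equation}
If $f$ vanishes identically on one side of a link $e$, then so does $f^t$ whenever $t_e=0$.
\end{Lemma}

\begin{proof}
The series in \eqref{rec} converges for small $t$ by Cauchy's estimates. By \eqref{laurent}, the difference of the two sides has only positive powers of $\xi_p$ at each puncture. Its product with $\omega$ extends to a holomorphic form on $\tilde Z$, so it is zero. Formula \eqref{Bexp} comes from the constant term of a product of two series \eqref{laurent}. For the last assertion, replace $f^t$ by zero on the given side. When $t_e=0$ this is another extension of $f$, so it equals $f^t$.
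\end{proof}

\subsection{Rational vertices}
If $\tilde Z$ is a union of spheres, there are two cases.

If $\tilde Z\to Z$ is \emph{unramified}, choose one of its two sheets and a coordinate $z$ on $Z$. Let $\rho_p=\pm r_p$ be the residue of $\omega$ at $p$ on this sheet, and normalize $\xi_p=z-p+\cdots$. Then
\begin{equation}\label{unram}
\theta_p(f)=f'(p),\qquad h_p\omega=\rho_p\,\frac{dz}{(z-p)^2}.
\end{equation}

If it is \emph{ramified}, choose a coordinate $z$ on $\tilde Z$ with $\iota(z)=-z$, and use $u=z^2$ on $Z$. Zeros of odd order can only lie at $u=0,\infty$. Let $z_p$ be a point above the puncture $u_p$, with residue $\rho_p$, and normalize $z=z_p(1+\xi_p+\cdots)$. Then
\begin{equation}\label{ram}
\theta_p(f)=2u_pf'(u_p),\qquad h_p\omega=2\rho_pz_p\,\frac{u+u_p}{(u-u_p)^2}\,dz.
\end{equation}
This form does not vanish at $z=0$ or at $z=\infty$.

Suppose in particular that $Z$ contains a single zero, of order one, placed at $\infty$. There are then two punctures $u=\alpha,\beta$, and we scale $u$ so that $\alpha-\beta=1$. The form $\omega$ is a multiple of $dz/((u-\alpha)(u-\beta))$, and so
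\begin{equation}\label{biv}
r_\alpha^2\,\alpha=r_\beta^2\,\beta,\qquad
h_\alpha=\frac{(u+\alpha)(u-\beta)}{u-\alpha},\qquad
h_\beta=-\frac{(u+\beta)(u-\alpha)}{u-\beta}.
\end{equation}
The first relation shows that $\alpha$ and $\beta$ are nonzero real numbers of the same sign.

\section{Eigenforms near a cusp}\label{eig}

\subsection{Degrees}
Part (1) of the following lemma is the filtration of \cite{YZ}, used as in \cite{BHM}.

\begin{Lemma}\label{rigid}
\begin{enumerate}
\item For each $w\ge0$, the forms $f\omega$ with $f$ of weight at most $w$ make up a subbundle of $\EE$ over $\overline C$, which is a sum of some of the $\EE_k$.
\item Suppose that all $d_i$ equal the same $d\in\{1,2\}$. Write a nonconstant eigenfunction near $x_i$ as $a_i/\zeta_i+O(1)$, where $q=\zeta_i^d\,d\zeta_i^2$. Then $(a_1:\dots:a_n)$ is locally constant on $\overline C$.
\end{enumerate}
\end{Lemma}

\begin{proof}
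Let $\TT_i$ be the tangent line of the quotient curve at $x_i$. The leading coefficient of $q$ is an isomorphism $\EE_1^2\cong\TT_i^{-(d_i+2)}$, so
$$\deg\TT_i=-\frac{2}{d_i+2}\deg\EE_1<0.$$
A function is determined up to a constant by its polar parts, and these can be prescribed freely, also at a cusp. So $\bigoplus_{k\ge2}\EE_k\otimes\EE_1^{-1}$ is isomorphic to the bundle of polar parts. Filter the latter by weight. The quotient of weight $w$ is a direct sum of powers $\TT_i^a$, all of degree $-w\deg\EE_1$. This is therefore the Harder--Narasimhan filtration. For a sum of line bundles that filtration consists of partial sums, which proves (1).

In (2) the bundle of polar parts is $\bigoplus\TT_i$. Each component $\EE_k\otimes\EE_1^{-1}\to\TT_i$ is a map between line bundles of the same degree, so it vanishes everywhere or nowhere. For two nonzero components, $(a_i/a_j)^{d+2}$ is a well-defined holomorphic function on $\overline C$, and is thus constant.
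\end{proof}

\begin{Lemma}\label{link}
If $n\ge2$, some cusp has a link.
\end{Lemma}

\begin{proof}
The functions with at most a simple pole at $x_1$ and no other pole form, modulo constants, the bundle $\TT_1$. The map $f\mapsto df(x_2)$ goes from $\TT_1$ to $\TT_2^{-1}$. It is nonzero whenever $x_1$ and $x_2$ lie on the same sphere. It must vanish somewhere, since $\deg\TT_1<0<\deg\TT_2^{-1}$.
\end{proof}

\subsection{Means}

\begin{Lemma}\label{means}
\begin{enumerate}
\item At any cusp the core curves span a space of dimension at least $[K:\Q]$. If the cusp is not rational, the eigenfunctions of some $\EE_k$ have zero means near it.
\item If the cusp is rational and $f\in R_0$ is an eigenfunction, then $f^t$ is an eigenfunction along $C$.
\item If $[K:\Q]=g$, every cusp is rational. After scaling, the $r_e$ span $K$ over $\Q$, and the eigenfunctions $f_\sigma\in R_0$ have values $f_\sigma(e)=\sigma(r_e)/r_e$.
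\end{enumerate}
\end{Lemma}

\begin{proof}
Let $1+M$ be the monodromy. All the twists have the same sign, so $\ker M$ is the annihilator of the core curves. The cusp is rational exactly when $M$ has rank $g$. The nilpotent map $M$ preserves each $\mathbb L_k$ and has rank at most one there. Its rank is one on $\mathbb L_{\rm id}$, hence on each conjugate. This gives (1).

At a rational cusp, the periods of $\mathbb L_k$ on the core curves lie on a fixed line. They are not all zero for a generator of $\EE_k$ at the cusp. So a local generator can be scaled to have constant periods, which is (2). In (3) these lines are spanned by the vectors $(\sigma(r_e))_e$. The $g$ vectors are independent, so the $r_e$ span $K$.
\end{proof}

Put $V=R_0/\C$, and identify it with the space of polar parts at the $x_i$. At a rational cusp, let $N(t)$ be the endomorphism of $V$ that sends $f$ to the polar parts of $f^t$. Lemmas~\ref{rigid} and~\ref{means} give the following.

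\begin{Corollary}\label{diag}
At a rational cusp and along $C$, the weight of $f^t$ is at most that of $f$, for every $f\in R_0$. If all $d_i$ equal the same $d\in\{1,2\}$, then along $C$ the map $N(t)$ is diagonal in the basis of nonconstant eigenfunctions of $X_0$.
\end{Corollary}

\subsection{Orthogonality}
The next lemma is a form of the Ahlfors--Rauch formula. At $t=0$, part (1) is the relation between moduli and circumferences used in \cite[Section 5]{HLM}.

\begin{Lemma}\label{orth}
Let the cusp be rational.
\begin{enumerate}
\item If $f$ and $\tilde f$ are eigenfunctions for different lines, then $B^t(f,\tilde f)=0$ along $C$.
\item Suppose that $[K:\Q]=g$, and that $\Xi\in\hat R_0$ is $B^0$-orthogonal to $R_0$. Then $B^t(\Xi,f)=0$ along $C$ for all $f\in R_0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $\varepsilon=e^{2\pi i\tau}$. Identify the fibres near $\tau_0$ by diffeomorphisms that are the identity outside the middle parts of the cylinders, in such a way that $\omega_\tau=\omega_{\tau_0}+(\tau-\tau_0)\,d\phi$. Here $\phi$ is a function of the height in each cylinder, and its increment across the cylinder is a fixed multiple of $\mu_er_e$. For a family of forms $\eta=f^t\omega$ we have $\partial_\tau\eta=(\partial_\tau f^t)\,\omega+f^td\phi$. For $\tilde f\in R_0$, integration along the core curves first gives
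$$\int_X\tilde f^t\omega\wedge\partial_\tau\eta=c\,B^t(f,\tilde f)$$
with a constant $c\ne0$. In (1) the class of $\partial_\tau\eta$ lies in the same $\mathbb L_k$ as $\eta$, so the integral is zero.

For (2), let $P$ and $\iota P$ lie above a zero $x_i$ of even order. By Theorem~\ref{moeller}, a positive multiple of $P-\iota P$ is the divisor of a function $F$. The form $\eta=dF/F$ is anti-invariant. Its periods lie in $2\pi i\Z$, so they are constant. Hence $\eta=\Xi_i^t\omega$ for some $\Xi_i\in\hat R_0$, and $\partial_\tau\eta$ is smooth and exact. So $B^t(\Xi_i,R_0)=0$ along $C$. The $\Xi_i$ span a complement of $R_0$ in $\hat R_0$. The form $B^0$ is nondegenerate on $R_0$, because the $f_\sigma$ are orthogonal and have real values at the edges. Thus $\Xi$ is a linear combination of the $\Xi_i$.
\end{proof}

\section{Veech surfaces in $\LL$}\label{secL}

\begin{Theorem}\label{veechL}
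A Veech surface in $\LL$ whose trace field is not $\Q$ is an unramified double cover of a surface in $\HH(2)$.
\end{Theorem}

Here $g=3$ and $[K:\Q]\ge2$, so the previous sections apply. By Lemma~\ref{link} we may choose a cusp with two vertices $Z\ni x_1$ and $Z'\ni x_2$, joined by a link $e_0$. On $\tilde Z$ the form $\omega$ has one double zero, two poles from the link, and two poles from each leg. So either $Z$ has one leg and $\tilde Z$ is a sphere, or $Z$ has no leg and $\tilde Z$ is a torus. The same holds for $Z'$.

\begin{Claim}
Both vertices have a leg.
\end{Claim}

\begin{proof}
With no legs, the core curves span a line, contrary to Lemma~\ref{means}(1). Suppose that only $Z$ has a leg. The stable forms on $X_t$ with zero means make up a line bundle over the polydisc. Let $f^t\omega$ generate it. By Lemma~\ref{means}(1), $f^t$ is an eigenfunction along $C$.

When $t_0=0$, the form $f^t\omega$ vanishes on the side of $Z$, which has arithmetic genus one. On the torus $\tilde Z'$ the form $f^0\omega$ is holomorphic and has no zeros. Hence $\theta_{\bar p}(f^0)\ne0$, where $p\in Z$ is the puncture of the link. Formula \eqref{rec} still holds on $Z$, with the same proof, and gives
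$$f^t=t_0\bigl(\theta_{\bar p}(f^0)\,h_p+O(t)\bigr).$$
By \eqref{biv}, $h_p$ has a pole at $x_1$. So the polar part of $f^t$ at $x_1$ vanishes at the cusp but not nearby. This contradicts Lemma~\ref{rigid}(2).
\end{proof}

The cusp is thus rational, with legs $e_1$ on $Z$ and $e_2$ on $Z'$. We use the coordinates \eqref{biv}, with the leg at $\alpha$ and the link at $\beta=\alpha-1$. Primes refer to $Z'$. Put
$$s=\alpha+\beta,\qquad\kappa=\tfrac12-2\beta,\qquad T_1=2\alpha t_1,\qquad T_2=2\alpha't_2.$$
The functions $u$ and $u'$, extended by constants, form a basis of $V$.

\begin{Lemma}\label{Nexp}
In this basis $N_{11}=1+T_1+O(t^2)$, $N_{22}=1+T_2+O(t^2)$, and
\begin{align*}
N_{21}&=-2\beta\, t_0\bigl(1-sT_1+s'T_2+(\kappa+\tfrac12)\kappa'\,t_0+O(t^2)\bigr),\\
N_{12}&=-2\beta' t_0\bigl(1+sT_1-s'T_2+(\kappa'+\tfrac12)\kappa\, t_0+O(t^2)\bigr).
\end{align*}
\end{Lemma}

\begin{proof}
By \eqref{ram} and \eqref{biv}, $h_\alpha\sim u$ and $h_\beta\sim-u$ at infinity, and
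$$\theta_\beta(h_\alpha)=-2\beta s,\qquad\theta_\alpha(h_\beta)=-2\alpha s.$$
Write $z=z_\beta(1+v)$ and $\xi=\xi_\beta$. The equation $\omega=\rho_\beta\,d\xi/\xi$ reads
$$\xi\frac{dv}{d\xi}=-\frac{(u-\alpha)(u-\beta)}{2\beta}=v+\kappa v^2+\cdots.$$
So $v=\xi+\kappa\xi^2+\cdots$ and $u=\beta(1+2\xi+(2\kappa+1)\xi^2+\cdots)$. The leading coefficient of $h_{\beta,k}$ at infinity is a fixed multiple of the sum of the finite residues of $z\,h_{\beta,k}\omega$, and hence of the coefficient of $\xi^k$ in $v$. Thus $h_{\beta,2}\sim-\kappa u$.

Apply \eqref{rec} to the first basis vector $f$. On $Z$ we get $f^t=u+T_1h_\alpha+O(t^2)$. This gives $N_{11}$, and also $f^t_{\beta,1}=2\beta(1-sT_1)+O(t^2)$. On $Z'$ the first-order term is $2\beta t_0h_{\beta'}$, so $f^t_{\alpha',1}=-4\alpha's'\beta t_0+O(t^2)$. A second application of \eqref{rec} gives, on $Z'$,
$$f^t=\beta+2\beta t_0(1-sT_1)\,h_{\beta'}+\beta(2\kappa+1)t_0^2\,h_{\beta',2}-2\beta s't_0T_2\,h_{\alpha'}+O(t^3).$$
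The error is divisible by $t_0$, by the last assertion of Lemma~\ref{plumb}. This gives $N_{21}$. The other two entries follow by symmetry.
\end{proof}

\begin{Lemma}
We have $\beta=\beta'$, and $N_{12}=N_{21}$ along $C$.
\end{Lemma}

\begin{proof}
Let $(a,b)$ and $(\tilde a,\tilde b)$ be the coordinates of the two nonconstant eigenfunctions. Along $C$ they are eigenvectors of $N$, by Corollary~\ref{diag}. So they are the two zeros of the binary form $N_{21}X^2+(N_{22}-N_{11})XY-N_{12}Y^2$, that is,
\begin{equation}\label{prop}
(N_{21}:N_{11}-N_{22}:-N_{12})=(b\tilde b:a\tilde b+\tilde ab:a\tilde a).
\end{equation}
In particular $N_{21}/N_{12}$ is constant along $C$, equal to its limit $\beta/\beta'$. We may scale so that $b\tilde b=\beta$ and $a\tilde a=-\beta'$. Put $\gamma=a\tilde b+\tilde ab$. The linear part of \eqref{prop} is
$$\dot T_1-\dot T_2=-2\gamma\,\dot t_0.$$
On the other hand, Lemma~\ref{orth}(1), together with \eqref{Bexp}, \eqref{ram} and \eqref{biv}, gives
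$$\beta\dot T_1\,a\tilde a+\beta'\dot T_2\,b\tilde b+2\beta\beta'\gamma\,\dot t_0=0,\qquad\text{that is,}\qquad\dot T_1-\dot T_2=2\gamma\,\dot t_0.$$
Hence $\dot T_1=\dot T_2$ and $\gamma\dot t_0=0$. By Lemma~\ref{Nexp},
$$\frac{N_{21}}{N_{12}}=\frac{\beta}{\beta'}\bigl(1-2sT_1+2s'T_2+(\beta-\beta')t_0+O(t^2)\bigr).$$
This is constant along $C$, and $s-s'=2(\beta-\beta')$. Therefore
$$(\beta-\beta')(\dot t_0-4\dot T_1)=0.$$

Suppose that $\beta\ne\beta'$. Then $\dot t_0=4\dot T_1=4\dot T_2$. Some edge is active, so all three are. Thus the three moduli are equal and $\gamma=0$. The first eigenfunction has values $(c,c+a,c+b)$ at $(e_0,e_1,e_2)$ for some $c$, and similarly for the second. The two are $B^0$-orthogonal to each other and to $1$. Eliminating the constants gives
$$W_1(W_0+W_2)\,a\tilde a+W_2(W_0+W_1)\,b\tilde b-W_1W_2\,\gamma=0,$$
so $\beta(1+W_0/W_1)=\beta'(1+W_0/W_2)$. As the moduli are equal, \eqref{biv} gives $W_0/W_1=2\alpha/\beta$ and $W_0/W_2=2\alpha'/\beta'$. We obtain $3\beta+2=3\beta'+2$, a contradiction.
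\end{proof}

\begin{proof}[Proof of Theorem~\ref{veechL}]
We have $\beta=\beta'$, and the residues at the link are $\pm r_0$ on both sides. After replacing $z'$ by $-z'$ if necessary, the exchange $z\leftrightarrow z'$ therefore preserves $\omega$. It respects the nodes, since each node joins opposite residues, and it respects the coordinates $\xi_p$. So it induces isomorphisms
$$(X_{(t_0,t_1,t_2)},\omega)\cong(X_{(t_0,t_2,t_1)},\omega).$$
It follows that $N_{21}-N_{12}$ is antisymmetric in $t_1$ and $t_2$. By Lemma~\ref{Nexp},
$$N_{21}-N_{12}=t_0\,(t_1-t_2)\bigl(8\alpha\beta s+O(t)\bigr).$$
Here $s\ne0$, because $\alpha$ and $\beta$ have the same sign. The left side vanishes along $C$, so $t_1=t_2$ along $C$.

The surfaces near the cusp, and hence all surfaces in the orbit, have an involution that preserves $\omega$ and exchanges its zeros. It cannot fix a regular point, since it is a local translation. The quotient lies in $\HH(2)$.
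\end{proof}

\section{Several zeros: reduction steps}\label{several}

\begin{Theorem}\label{none}
If $[K:\Q]=g$, then $q$ has only one zero.
\end{Theorem}

We assume that $[K:\Q]=g$ and $n\ge2$, and fix a cusp with a link. It is rational, and every vertex meets a link. We first reduce to the cases where all $d_i=2$ or all $d_i=1$, and then exclude both.

\subsection{The orders of the zeros}

\begin{Lemma}\label{tors}
Let $\Xi\in\hat R_0$ be $B^0$-orthogonal to $R_0$, and let $p$ be a puncture of a link $e$. If $\Xi$ vanishes identically on the side of $\bar p$, then $\theta_p(\Xi)=0$.
\end{Lemma}

\begin{proof}
Choose $f\in R_0$ that vanishes on the side of $p$ and has a single simple pole, on the vertex of $\bar p$. Then $\theta_{\bar p}(f)\ne0$. By Lemma~\ref{plumb}, $\Xi^tf^t=0$ when $t_e=0$, and
$$B^t(\Xi,f)=t_e\bigl(W_e\,\theta_p(\Xi)\theta_{\bar p}(f)+O(t)\bigr).$$
This vanishes along $C$ by Lemma~\ref{orth}(2).
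\end{proof}

\begin{Lemma}\label{even}
A zero of even order lies on an unramified vertex, and is the only zero on that vertex.
\end{Lemma}

\begin{proof}
If it lies on a ramified vertex, under the points $z=\pm P$, consider the form $d\log\frac{z-P}{z+P}$. If two zeros $x,x'$ lie on an unramified vertex, consider $\pm d\log\frac{z-x}{z-x'}$ on the two sheets. In both cases the form has no zeros. Divide it by $\omega$ and extend by zero. The resulting $\Xi\in\hat R_0$ vanishes at every edge, so it is $B^0$-orthogonal to $R_0$. Its zeros at the punctures of the vertex are simple, contrary to Lemma~\ref{tors}.
\end{proof}

\begin{Lemma}
Either all $d_i$ equal $1$ or all $d_i$ equal $2$.
\end{Lemma}

\begin{proof}
Let $x_i\in Z$ and $x_j\in Z'$ lie on adjacent vertices, and let $p\in Z$ be the puncture of the link. Choose $f\in R_0$ with a single simple pole at $x_j$, vanishing on the side of $Z$. By Lemma~\ref{plumb}, $f^t=t_p(\theta_{\bar p}(f)h_p+O(t))$ on $Z$, with $\theta_{\bar p}(f)\ne0$. By Lemma~\ref{even}, \eqref{unram} and \eqref{ram}, the form $h_p\omega$ does not vanish above $x_i$. So along $C$ the function $f^t$ has a pole of order $\lceil d_i/2\rceil$ at $x_i$. Corollary~\ref{diag} gives
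$$\frac{\lceil d_i/2\rceil}{d_i+2}\le\frac1{d_j+2}.$$
The same holds with $i$ and $j$ exchanged, so $d_i=d_j\le2$. The tree is connected, and the lemma follows.
\end{proof}

\subsection{Zeros of order two}
Suppose that all $d_i=2$. By Lemma~\ref{even}, each vertex $Z$ is unramified and has one zero, which we place at $\infty$. It has three punctures, and on one sheet $\omega=c_Z\,dz/\prod_p(z-p)$. On $Z$, the elements of $R_0$ and $\hat R_0$ are the polynomials of degree at most one and at most two.

Suppose that the tree contains a path $Z,Z',Z''$. Let $\Xi\in\hat R_0$ take the value $\rho_p/W_p$ at each puncture $p\in Z$, and the value $0$ at all other edges. By the residue theorem on $Z$, it is $B^0$-orthogonal to $R_0$. It vanishes on $Z''$ and beyond. On $Z'$ it is a nonzero quadratic with two distinct roots, one of them at the link to $Z''$. This contradicts Lemma~\ref{tors}.

So there are two vertices $Z,Z'$, and $g=3$. Choose the two sheets so that the residue at the link is the same number $\rho_0$ on both. By Lemma~\ref{plumb} and \eqref{unram}, in the basis $z,z'$ of $V$,
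$$N_{12}=t_0\bigl(\rho_0/c_Z+O(t)\bigr),\qquad N_{21}=t_0\bigl(\rho_0/c_{Z'}+O(t)\bigr).$$
Relation \eqref{prop} holds for the two nonconstant eigenfunctions $f=(a,b)$ and $\tilde f=(\tilde a,\tilde b)$, for the same reason as before. It gives $c_Z\,a\tilde a+c_{Z'}\,b\tilde b=0$. By the residue theorem for $f\tilde f\omega$, this says that $\sum_p\rho_pf(p)\tilde f(p)=0$, the sum being over all six punctures. With Lemma~\ref{means}(3) and the residue theorem for $\omega$, we have
$$\sum_p\frac{\Nm(\rho_p)}{\rho_p^2}=0,\qquad\sum_p\rho_p=0,$$
where $\Nm$ is the norm of $K/\Q$. Put $v_p=(1/\sigma(\rho_p))_\sigma\in\R^3$. These two identities and their conjugates are the diagonal and off-diagonal entries of the matrix identity
$$\sum_p\Nm(\rho_p)\,v_pv_p^{\mathsf T}=0.$$
Let $\rho_1,\rho_2$ be the residues at the legs of $Z$. Moving the two legs of $Z'$ to the right side shows that
$$2\Nm(\rho_0)v_0v_0^{\mathsf T}+\Nm(\rho_1)v_1v_1^{\mathsf T}+\Nm(\rho_2)v_2v_2^{\mathsf T}$$
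has rank at most two. So $1/\rho_0,1/\rho_1,1/\rho_2$ are dependent over $\Q$. Since $\rho_0=-\rho_1-\rho_2$, the ratio $\rho_1/\rho_2$ has degree at most two. It lies in a cubic field, so it is rational. The circumferences then span a space of dimension at most two over $\Q$, contrary to Lemma~\ref{means}(3).

\subsection{Zeros of order one}
Suppose that all $d_i=1$. Theorem~\ref{veechL} excludes $n=2$, so $n\ge3$. Every vertex is ramified. It has either one zero and two punctures, or two zeros and three punctures. In both cases a function on it is determined by its values at the punctures, and these are arbitrary. Hence there are exactly $g$ edges, and the $r_e$ form a basis of $K$.

The $f_\sigma$ are a $B^0$-orthogonal basis of the functions on the set of edges, and $W_ef_\sigma(e)^2=\sigma(W_e)$. With $W=\sum_eW_e$, Parseval's identity gives $\Tr_{K/\Q}(W_e/W)=1$. Thus
\begin{equation}\label{trace}
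\Tr(r_e^2/W)=1/\mu_e\ \text{ for a leg},\qquad\Tr(r_e^2/W)=1/(2\mu_e)\ \text{ for a link}.
\end{equation}

Decompose $V=\bigoplus_ZV_Z$ according to the location of the poles. For $p\in Z$, let $\nu_p\in V_Z$ be the polar part of $h_p/r_p^2$ at the zeros. Let $\delta_p\in V_Z$ be the polar part of the function equal to $1$ at $p$ and to $0$ at the other punctures of $Z$. For $p,p'\in Z$ put $\Omega_{pp'}=\theta_{p'}(\nu_p)-\theta_p(\nu_{p'})$.

\begin{Lemma}\label{local}
Let $p\ne p'$ be punctures of $Z$.
\begin{enumerate}
\item None of $\nu_p$, $\theta_p(\delta_p)$, $\theta_p(\delta_{p'})$, $\Omega_{pp'}$ is zero.
\item If $Z$ has three punctures, then $\nu_p\wedge\delta_p\ne0$. If in addition $p$ belongs to an active leg, then $\nu_p\wedge\delta_{p'}\ne0$ and $\theta_p\wedge\theta_{p'}\ne0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For two punctures, \eqref{biv} gives $\nu_\alpha=u/r_\alpha^2$, $\nu_\beta=-u/r_\beta^2$, $\delta_\alpha=-\delta_\beta=u$ and $\Omega_{\alpha\beta}=4\beta/r_\alpha^2$.

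For three punctures, $\omega=c\,u\,dz/\Pi(u)$ with $\Pi=(u-u_1)(u-u_2)(u-u_3)$, and $\rho_j=cz_j/(2\Pi'(u_j))$. For $\{j,k,l\}=\{1,2,3\}$, formula \eqref{ram} gives
$$\nu_j=\frac{4\Pi'(u_j)}{c^2}\Bigl(u-\frac{u_ku_l}{u}\Bigr),\qquad
\delta_j=\frac{u_j}{\Pi'(u_j)}\Bigl(u+\frac{u_ku_l}{u}\Bigr),$$
$$\theta_j\Bigl(au+\frac bu\Bigr)=2\Bigl(au_j-\frac b{u_j}\Bigr),\qquad
\Omega_{jk}=\frac{16}{c^2}(u_j-u_k)(u_ju_k-u_l^2).$$
All the assertions follow from these formulas once we know that $u_j^2\ne u_ku_l$ for every $j$, and that $u_j\ne-u_k$ when $j$ is an active leg.

We have $u_k(u_l-u_j)^2-u_l(u_k-u_j)^2=(u_l-u_k)(u_ku_l-u_j^2)$. So $u_j^2=u_ku_l$ implies $r_k=r_l$, which is impossible in a basis of $K$. Next, the relations $\sum\rho_jz_j=\sum\rho_j/z_j=0$ give
$$r_l^2=r_j^2+r_k^2+\rho_j\rho_k\,\frac{u_j+u_k}{z_jz_k}.$$
If $u_j=-u_k$ and $j$ is a leg, then \eqref{trace} gives $1/\mu_l>1/\mu_j$. So $j$ is not active.
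\end{proof}

Put $A_p=r_p^2\dot t_p$. Up to a constant factor, the linear parts of $N$ and $B$ at $\dot t$ are
$$\dot N=\sum_pA_p\,\nu_p\otimes\theta_{\bar p},\qquad\dot B=\sum_pA_p\,\theta_p\otimes\theta_{\bar p}.$$
Both are diagonal in the basis of eigenfunctions, by Corollary~\ref{diag} and Lemma~\ref{orth}(1). So is the image in $V\otimes V$ of the tensor dual to $B^0$. This image is $\sum_eW_e^{-1}\delta_e\otimes\delta_e$, where $\delta_e=\delta_p$ for a leg and $\delta_e=\delta_p+\delta_{\bar p}$ for a link. Composing either symmetric tensor with $\dot N$ therefore gives a symmetric tensor:
\begin{align}
\sum_Z\ \sum_{\{p,p'\}\subset Z}A_pA_{p'}\,\Omega_{pp'}\ \theta_{\bar p}\wedge\theta_{\bar p'}&=0,\label{S1}\\
\sum_eW_e^{-1}\,\dot N\delta_e\wedge\delta_e&=0.\label{S2}
\end{align}
We examine the components of these equations, using Lemma~\ref{local} throughout.

\begin{Claim}\label{c1}
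If there are at least three vertices, no link is active.
\end{Claim}

\begin{proof}
Every link shares a vertex with another link. Let $p,p'\in Z$ be punctures of links leading to $Z'$ and $Z''$. The component of \eqref{S1} in $V_{Z'}^*\wedge V_{Z''}^*$ has a single term, so $A_pA_{p'}=0$. The component of \eqref{S2} in $V_{Z'}\wedge V_{Z''}$ is
$$\frac{A_p\,\theta_p(\delta_{p'})}{W_{p'}}\,\nu_{\bar p}\wedge\delta_{\bar p'}+\frac{A_{p'}\,\theta_{p'}(\delta_p)}{W_p}\,\nu_{\bar p'}\wedge\delta_{\bar p}=0.$$
So both $A_p$ and $A_{p'}$ vanish.
\end{proof}

If no link is active, then $\dot N$ preserves each $V_Z$. In that case \eqref{S2} gives, for each puncture $p'$ of a link,
\begin{equation}\label{S3}
\dot N\delta_{p'}\wedge\delta_{\bar p'}=\delta_{p'}\wedge\dot N\delta_{\bar p'}.
\end{equation}

\begin{Claim}\label{c2}
A vertex with three punctures has no active leg.
\end{Claim}

\begin{proof}
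Let $p\in Z$ belong to an active leg. If $Z$ has a second leg, it is inactive, by the component of \eqref{S1} in $\Lambda^2V_Z^*$. Let $p'\in Z$ belong to a link, leading to $Z'$.

If this link is active, the component of \eqref{S1} in $V_Z^*\wedge V_{Z'}^*$ is a nonzero multiple of $\theta_p\wedge\theta_{\bar p'}$ plus an element of $\theta_{p'}\wedge V_{Z'}^*$. This contradicts $\theta_p\wedge\theta_{p'}\ne0$.

If it is inactive, then no link is active, by Claim~\ref{c1}. By \eqref{S3}, the vector $\dot N\delta_{p'}=A_p\theta_p(\delta_{p'})\nu_p$ is a multiple of $\delta_{p'}$. This contradicts $\nu_p\wedge\delta_{p'}\ne0$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{none}]
Suppose that a link is active. Then there are two vertices. Since $n\ge3$, one of them, $Z$, has three punctures. Let $p\in Z$ belong to the link. By Claim~\ref{c2}, the component of \eqref{S2} in $\Lambda^2V_Z$ is $W_p^{-1}A_p\,\theta_{\bar p}(\delta_{\bar p})\,\nu_p\wedge\delta_p$. This is not zero, a contradiction.

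So every active edge is a leg on a vertex with two punctures. Take such a leg $p$, and let $p'$ be the other puncture of its vertex. The adjacent vertex has no active leg, for otherwise $n=2$. So the right side of \eqref{S3} vanishes. The left side is $A_p\theta_p(\delta_{p'})\,\nu_p\wedge\delta_{\bar p'}\ne0$, again a contradiction.
\end{proof}

\section{The minimal stratum}\label{minimal}

\begin{Theorem}\label{min}
Let $g\ge3$. An algebraically primitive Veech surface in $\HH^\hyp(2g-2)$ lies in the orbit of the double regular $(2g+1)$-gon or of the regular $4g$-gon.
\end{Theorem}

We first determine the moduli at every cusp. Lee \cite{Le2} did this for $g\ge5$ by studying the Galois group of $K$. The argument below works for all $g\ge3$.

\subsection{The moduli}

\begin{Proposition}\label{moduli}
At every cusp the moduli are proportional to $(1,\dots,1,m)$, with $m=1$ or $m=2$.
\end{Proposition}

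There is one vertex. It is ramified, and we place the zero at $\infty$. It has $g$ legs, at $u_j=z_j^2$, and $\omega=c\,dz/\Pi(u)$ with $\Pi=\prod(u-u_j)$. We choose the signs of the $z_j$ so that $r_j=c/(2z_j\Pi'(u_j))$. The space $R_0$ consists of the polynomials in $u$ of degree less than $g$. By Lemma~\ref{rigid}(1), there is one eigenfunction of each degree.

\begin{Claim}\label{lin}
The numbers $\dot t_ju_j$ are the values at the $u_j$ of a polynomial of degree at most one. The moduli are proportional to $(1,\dots,1,m)$ for an integer $m\ge1$.
\end{Claim}

\begin{proof}
Apply Corollary~\ref{diag} and \eqref{rec} to $f=u$. We find that $\sum_j\dot t_ju_jh_j=O(u)$ at infinity. By \eqref{ram},
$$h_j=\frac{\Pi(u)}{\Pi'(u_j)}\sum_{k\ge0}(2k+1)\,u_j^k\,u^{-k-1}.$$
So $\sum_j\dot t_ju_j\cdot u_j^k/\Pi'(u_j)=0$ for $0\le k\le g-3$. By Lagrange interpolation this is the first assertion. It follows that at most one leg, say the last, is inactive.

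If $\mu_g$ were not a multiple of $\mu_1$, the only monomial in $t$ of order $\varepsilon^{\mu_g}$ would be $t_g$. Then $h_g=O(u)$. But $h_g$ has a pole of order $g-1\ge2$.
\end{proof}

From now on suppose that $m>1$. Put $\ell=g-1$, and scale $z$ so that $z_g=1$.

\begin{Claim}
There is a number $b$ such that
\begin{equation}\label{stieltjes}
\sum_{k\le\ell,\ k\ne j}\frac{2}{u_j-u_k}+\frac{1+1/m}{u_j-1}+\frac{b}{u_j}=0\qquad(1\le j\le\ell).
\end{equation}
\end{Claim}

\begin{proof}
By Claim~\ref{lin}, $\dot t_ju_j$ is proportional to $u_j-1$. So the linear part of $B^t(u,P)$ at $\dot t$ is a nonzero multiple of $\sum_jW_ju_j(u_j-1)P'(u_j)$. By Lemma~\ref{orth}(1), this vanishes for every eigenfunction $P$ of degree other than one. Hence there is a polynomial $\psi$ of degree at most one with
$$\sum_jW_j\bigl(u_j(u_j-1)P'(u_j)+\psi(u_j)P(u_j)\bigr)=0\qquad(\deg P<g).$$
We may take $W_j=(\mu_j/\mu_1)/(u_j\Pi'(u_j)^2)$ here. The finite residues of $(u-1)P\,du/\Pi^2$ also sum to zero. This is a second relation of the same shape, with the same coefficients of $P'(u_j)$. The values $P(u_j)$ are arbitrary, so their coefficients agree as well. For $j=g$ this gives $\psi(1)=1/m$. For $j\le\ell$ it gives
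$$\frac{\psi(u_j)}{u_j(u_j-1)}=-\frac1{u_j-1}-\sum_{k\le\ell,\ k\ne j}\frac2{u_j-u_k}.$$
This is \eqref{stieltjes} with $b=-\psi(0)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{moduli}]
We use a duality from \cite{BHM,Le2}. We have $\sum_jr_jz_jP(u_j)=0$ for $\deg P\le g-2$. So the vector $(z_j/(\mu_jr_j))_j$ is $B^0$-orthogonal to these polynomials, and is proportional to the values of the eigenfunction $f_{\sigma_0}$ of degree $g-1$. This means that
$$z_j=\sigma_0(v_j),\qquad\text{where }v_j=\frac{\mu_jr_j}{\mu_gr_g}\in K.$$
By conjugation, for \emph{every} embedding $\sigma$ the positive numbers $u_j=\sigma(v_j)^2$ satisfy \eqref{stieltjes} with some real $b$. Let $S_\sigma=\sum_{j\le\ell}\sigma(v_j)^2$. Multiply \eqref{stieltjes} by $u_j(u_j-1)$ and sum over $j$ to get
$$(2\ell-1+1/m)\,S_\sigma-\ell(\ell-1)=b\,(\ell-S_\sigma).$$
If $S_\sigma<\ell$, the smallest $u_j$ is less than $1$, and its equation shows that $b>0$. So in all cases
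\begin{equation}\label{lower}
S_\sigma>\frac{\ell(\ell-1)}{2\ell-1+1/m}.
\end{equation}

The orthogonality of the $f_\sigma$ says that the $g$ vectors $(\sigma(v_1),\dots,\sigma(v_\ell),m^{-1/2})$ are orthogonal in $\R^g$. Parseval's identity for the last coordinate vector gives
\begin{equation}\label{parseval}
\sum_\sigma\frac1{1+mS_\sigma}=1.
\end{equation}
So $S_\sigma\le\ell/m$ for some $\sigma$. With \eqref{lower} this gives $m(\ell-1)\le2\ell-1$. Hence either $m=2$, or $m=3$ and $\ell=2$.

In the last case \eqref{lower} gives $S_\sigma>3/5$ for all $\sigma$, and then \eqref{parseval} gives $S_\sigma<5/6$. Eliminating $b$ from the two equations \eqref{stieltjes}, we find that $D_\sigma=\sigma(v_1)^2-\sigma(v_2)^2$ satisfies
$$D_\sigma^2=\frac{S_\sigma(2-S_\sigma)^2}{S_\sigma+8/3}>\frac7{30}>\frac19.$$
Two of the three numbers $D_\sigma$ have the same sign. For these two embeddings $\sigma,\sigma'$,
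$$|\sigma(v_1)\sigma'(v_1)+\sigma(v_2)\sigma'(v_2)|\ge\sqrt{D_\sigma D_{\sigma'}}>\tfrac13.$$
By orthogonality the left side equals $1/m=1/3$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{min}}
The rest of the argument is Lee's \cite[Section 4]{Le2}. We repeat it because it is stated there for $g\ge5$.

Let $\chi$ be the orbifold Euler characteristic of the Teichm\"uller curve, let $\nu$ be its number of cusps, and let $D$ be the degree of the cover $C$. By the proof of Lemma~\ref{rigid},
$$\deg\EE=\sum_{a=0}^{g-1}\Bigl(1-\frac{2a}{2g-1}\Bigr)\deg\EE_1=\frac{g^2}{2g-1}\cdot\frac{D|\chi|}2.$$
By Proposition~\ref{moduli}, each cusp is fixed by an affine multitwist made of at most $g+1$ Dehn twists. So the number $\delta$ of nodes over $\overline C$, counted with multiplicity, is at most $(g+1)\nu D$. Every node is nonseparating and fixed by $\iota$. The Cornalba--Harris relation \cite{CH} then reads $(8g+4)\deg\EE=g\delta$, and we get
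$$|\chi|\le\frac{(2g-1)(g+1)}{2g(2g+1)}\,\nu<\frac\nu2.$$
The only orbifolds satisfying this are the triangle orbifolds
$$(\infty,\infty,\infty),\quad(3,3,\infty),\quad(3,4,\infty),\quad(3,5,\infty),\quad(2,k,\infty),\quad(k,\infty,\infty).$$
The first four have trace fields of degree at most two. In the last two $K=\Q(\cos\frac\pi k)$, so $2g=\varphi(2k)\le k$.

At the point of order $k$, the sphere has a rotation of order at least $2g$ that fixes the zero of $q$ and permutes its $2g+1$ poles. So the curve is $y^2=x^{2g+1}-1$ or $y^2=x(x^{2g}-1)$, and $\omega$ is a multiple of $dx/y$. These are the two polygon surfaces. \qed

\section{Orbit closures}\label{closures}

\begin{proof}[Proof of Theorem~\ref{Cl}]
By Theorem~\ref{none}, the surface lies in a hyperelliptic component. For $\HH^\hyp(2g-2)$ we apply Theorem~\ref{min}. In $\HH^\hyp(g-1,g-1)$ the only possibility is the regular $(4g+2)$-gon, by \cite{Wi,Le1}. The three polygon surfaces are Veech surfaces \cite{Ve,Ve2}. The trace field is $\Q(\cos\frac{\pi}{2g+1})$ for those in (1), and $\Q(\cos\frac\pi{2g})$ for the $4g$-gon. These fields have degree $g$ exactly under the stated conditions.
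\end{proof}

By \cite{EMM}, an orbit closure is an affine invariant submanifold. The image of its tangent space in absolute cohomology is symplectic \cite{AEM}, and half the dimension of this image is the \emph{rank}. If all zeros are Weierstrass points, every relative period is half of an absolute period. The dimension of the orbit closure is then twice its rank. In particular rank one means a closed orbit, and hence a Veech surface by Smillie's theorem \cite{SW}.

\begin{proof}[Proof of Theorem~\ref{A}]
The locus $\LL$ is connected of dimension six, so it is the only orbit closure of rank three. By \cite{AN}, the only orbit closure of rank two and dimension four in $\HH^\odd(2,2)$ is the locus of unramified double covers of surfaces in $\HH(2)$. In rank one, either $K=\Q$ and the orbit contains a square-tiled surface \cite{GJ}, or Theorem~\ref{veechL} applies. This proves the list, and shows that a surface whose orbit is not dense is a cover.

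Conversely, a torus cover in $\LL$ has discrete relative periods, so its orbit is closed. A cover of a surface of genus two is an unramified double cover, so it lies in the closed locus of rank two. Finally, a surface with cubic trace field is not a cover, as noted in Section~\ref{back}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By Theorem~\ref{none} the surface is not a Veech surface, so its orbit closure has rank at least two. Apisa \cite{Ap} proved that in a genus zero stratum with at most two zeros, every orbit closure of rank at least two is a full locus of covers of a genus zero stratum. If the covers had degree greater than one, then $(X,\omega)$ would cover a translation surface of lower genus. This is impossible when $[K:\Q]=g$. So the orbit closure is the whole hyperelliptic locus.
\end{proof}

\begin{thebibliography}{EMM}
\bibitem[Ap]{Ap} P.~Apisa, \emph{Billiards in right triangles and orbit closures in genus zero strata}, arXiv:2110.07540.
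\bibitem[AN]{AN} D.~Aulicino, D.-M.~Nguyen, \emph{Rank two affine submanifolds in $\HH(2,2)$ and $\HH(3,1)$}, Geom. Topol. 20 (2016).
\bibitem[AEM]{AEM} A.~Avila, A.~Eskin, M.~M\"oller, \emph{Symplectic and isometric $SL(2,\R)$-invariant subbundles of the Hodge bundle}, J. Reine Angew. Math. 732 (2017).
\bibitem[BHM]{BHM} M.~Bainbridge, P.~Habegger, M.~M\"oller, \emph{Teichm\"uller curves in genus three and just likely intersections in $\mathbf G_m^n\times\mathbf G_a^n$}, Publ. Math. IH\'ES 124 (2016).
\bibitem[CH]{CH} M.~Cornalba, J.~Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).
\bibitem[EFW]{EFW} A.~Eskin, S.~Filip, A.~Wright, \emph{The algebraic hull of the Kontsevich--Zorich cocycle}, Ann. of Math. 188 (2018).
\bibitem[EMM]{EMM} A.~Eskin, M.~Mirzakhani, A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $SL(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015).
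\bibitem[GJ]{GJ} E.~Gutkin, C.~Judge, \emph{Affine mappings of translation surfaces: geometry and arithmetic}, Duke Math. J. 103 (2000).
\bibitem[HN]{HN} X.~Hu, C.~Norton, \emph{General variational formulas for Abelian differentials}, Int. Math. Res. Not. (2020).
\bibitem[HLM]{HLM} P.~Hubert, E.~Lanneau, M.~M\"oller, \emph{Completely periodic directions and orbit closures of many pseudo-Anosov Teichm\"uller discs in $\mathcal Q(1,1,1,1)$}, arXiv:0707.0738.
\bibitem[Le1]{Le1} M.~Lee, \emph{Complete classification of algebraically primitive Teichm\"uller curves in $\Omega\mathcal M_g(g-1,g-1)^\hyp$}, arXiv:2609.24587.
\bibitem[Le2]{Le2} M.~Lee, \emph{Algebraically primitive Teichm\"uller curves in $\Omega\mathcal M_g(2g-2)^\hyp$}, arXiv:2609.26903.
\bibitem[MW]{MW} C.~Matheus, A.~Wright, \emph{Hodge--Teichm\"uller planes and finiteness results for Teichm\"uller curves}, Duke Math. J. 164 (2015).
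\bibitem[Mc]{Mc} C.~McMullen, \emph{Teichm\"uller curves in genus two: discriminant and spin}, Math. Ann. 333 (2005).
\bibitem[Mo1]{Mo1} M.~M\"oller, \emph{Variations of Hodge structures of a Teichm\"uller curve}, J. Amer. Math. Soc. 19 (2006).
\bibitem[Mo2]{Mo2} M.~M\"oller, \emph{Periodic points on Veech surfaces and the Mordell--Weil group over a Teichm\"uller curve}, Invent. Math. 165 (2006).
\bibitem[Mo3]{Mo3} M.~M\"oller, \emph{Finiteness results for Teichm\"uller curves}, arXiv:math/0509079.
\bibitem[SW]{SW} J.~Smillie, B.~Weiss, \emph{Minimal sets for flows on moduli space}, Israel J. Math. 142 (2004).
\bibitem[Ve1]{Ve} W.~Veech, \emph{Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. 97 (1989).
\bibitem[Ve2]{Ve2} W.~Veech, \emph{The billiard in a regular polygon}, Geom. Funct. Anal. 2 (1992).
\bibitem[Wi]{Wi} K.~Winsor, \emph{Uniqueness of the Veech 14-gon}, arXiv:2210.09702.
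\bibitem[YZ]{YZ} F.~Yu, K.~Zuo, \emph{Weierstrass filtration on Teichm\"uller curves and Lyapunov exponents}, J. Mod. Dyn. 7 (2013).
\end{thebibliography}
\end{document}
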